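\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\renewcommand{\theclaim}{A-\arabic{claim}}
\numberwithin{equation}{section}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb E}
\renewcommand{\Pr}[1]{\,\mathbb P\,\big\{\,#1\,\big\}\,}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\M}{\mathfrak M}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Vol}{\operatorname{Vol}}
\newenvironment{pf}[1][Proof]{\par\noindent{\em #1:}}{\hfill$\Box$\par\medskip}

\title[Large fluctuations of common zeroes]{The Jancovici--Lebowitz--Manificat law for common zeroes of Gaussian entire functions of several variables}
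\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f_1,\dots,f_m$ be independent Gaussian entire functions on $\C^m$ with covariance $e^{\langle z,w\rangle}$. The number $n(R)$ of their common zeroes in the ball of radius $R$ has mean $R^{2m}$. We show that, for all $m$ and all $\alpha>m-\frac12$, a deviation larger than $R^\alpha$ has probability $\exp[-R^{\phi_m(\alpha)+o(1)}]$, where $\phi_m$ consists of three explicit linear pieces. The case $m=1$ is the theorem of Nazarov, Sodin and Volberg.

For $m\ge2$, the growth of an entire map does not bound the number of its zeroes: the transcendental B\'ezout theorem is false. We prove a probabilistic substitute with the exact rate,
\[
\log\Pr{n(R)\ge k}\sim-\frac{k^{1+1/m}}{(m+1)!}\,\log\frac{k}{R^{2m}}\,,\qquad \frac k{R^{2m}}\to\infty\,.
\]
\end{abstract}

\maketitle

\section{Introduction}

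Fix a positive integer $m$, and let
\[
f_j(z)=\sum_{\beta\in\Z_+^m}\zeta_{j,\beta}\,\frac{z^\beta}{\sqrt{\beta!}}\,,\qquad z\in\C^m,\quad 1\le j\le m,
\]
with independent standard complex Gaussian coefficients $\zeta_{j,\beta}$. We call $F=(f_1,\dots,f_m)$ a {\em Gaussian Entire Map} (G.E.M.). Almost surely, its zero set $\cZ_F$ consists of isolated simple zeroes. The law of $\cZ_F$ is invariant under translations and unitary rotations. Bleher, Shiffman and Zelditch \cite{BSZ} showed that its correlation functions are the universal local limits for common zeroes of random sections of high powers of a positive line bundle. This includes the solutions of invariant random polynomial systems of large degree.

Let $\B$ be the unit ball of $\C^m$, and let $n(R)$ count the points of $\cZ_F$ in $R\B$. Then $\Ex n(R)=R^{2m}$. We determine how unlikely a deviation of any polynomial size is.

\begin{theorem}\label{thm1}
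Let $m\ge1$, $\alpha>m-\frac12$ and $\epsilon>0$. Then, for $R>R_0(m,\alpha,\epsilon)$,
\[
e^{-R^{\phi_m(\alpha)+\epsilon}}<\Pr{|n(R)-R^{2m}|>R^\alpha}<e^{-R^{\phi_m(\alpha)-\epsilon}},
\]
where
\[
\phi_m(\alpha)=\begin{cases}
2\alpha-(2m-1),& m-\frac12<\alpha\le 2m-1;\\
3\alpha-2(2m-1),& 2m-1\le\alpha\le 2m;\\
(1+\frac1m)\,\alpha,&\alpha\ge 2m\,.
\end{cases}
\]
\end{theorem}

In each of the three ranges we prove more.

\begin{theorem}\label{thm2}
{\rm(i)} There is $\nu=\nu(m)>0$ such that $\Var n(R)\sim\nu R^{2m-1}$. For $m-\frac12<\alpha<2m-1$ and either choice of the sign,
\[
\log\Pr{\pm(n(R)-R^{2m})>R^\alpha}\sim-\frac{R^{2\alpha-2m+1}}{2\nu}\,,\qquad R\to\infty .
\]
{\rm(ii)} If $R$ is large and $R^{2m-1}\log R\le\Lambda\le R^{2m}$, then
\[
\exp\Big(-\frac{C\Lambda^3}{R^{4m-2}}\Big)\le\Pr{|n(R)-R^{2m}|>\Lambda}\le\exp\Big(-\frac{c\Lambda^3}{R^{4m-2}}\Big).
\]
{\rm(iii)} If $R\ge1$ (fixed or not) and $k/R^{2m}\to\infty$, then
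\[
\log\Pr{n(R)\ge k}\sim-\frac{k^{1+1/m}}{(m+1)!}\,\log\frac k{R^{2m}}\,.
\]
\end{theorem}

Theorem~\ref{thm2} contains Theorem~\ref{thm1} for $\alpha\ne2m-1$. The remaining value follows because the probability is monotone in $\alpha$ and $\phi_m$ is continuous. At $\alpha=2m-1$ we obtain only the exponent, and we do not find the best constants in (ii).

\medskip

The function $\phi_1$ was found by Jancovici, Lebowitz and Manificat \cite{JLM} for the planar Coulomb gas. For $m=1$, Theorem~\ref{thm1} is due to Nazarov, Sodin and Volberg \cite{NSV}. Before them, Sodin and Tsirelson \cite{ST} had treated $\alpha=2$, and Krishnapur \cite{K} had obtained the lower bound for $1<\alpha<2$ and the asymptotics (iii), both for fixed $R$ and for $k=R^\alpha$. Later, Ghosh and Nishry \cite{GN} found the exact constant for $m=1$ and $\frac43<\alpha\le2$.

In several variables, deviations of the order of the mean were estimated for the zero hypersurface of a {\em single} function by Zrebiec \cite{Z}, and on compact manifolds by Shiffman, Zelditch and Zrebiec \cite{SZZ}. The latter paper asks for similar results for the common zeroes of $m$ sections. Part (ii) with $\Lambda$ of order $R^{2m}$ is such a result for the flat model. For the number of common zeroes in a domain of a compact manifold, Shiffman and Zelditch \cite{SZ} found the asymptotics of the variance, of which the one in (i) is the flat version, and Guo \cite{G} recently proved the central limit theorem. For G.E.M. with $m\ge2$, the best information on the upper tail that we know of in the literature is the finiteness of all moments of $n(R)$, which comes from the work of Gass and Stecconi \cite{GS} and of Ancona and Letendre \cite{AL}.

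The one-variable proofs rest on Jensen's formula, which bounds the number of zeroes by the growth of the function. No such bound exists for $m\ge2$. Cornalba and Shiffman \cite{CS} constructed entire maps of order zero whose number of isolated zeroes grows as fast as one wishes. The extra zeroes are almost degenerate, and a bound of B\'ezout type returns if one counts zeroes coarsely; see \cite{BPPSS}. So the main task is to show that a random map has few almost degenerate zeroes. At a zero $x$ of $F$, put
\[
J_F(x)=\det F'(x),\qquad J_F^*(x)=|J_F(x)|\,e^{-m|x|^2/2},
\]
and let $u_F(R,t)$ be the number of zeroes $x\in R\B$ with $J_F^*(x)\le e^{-t}$.

\begin{theorem}\label{thm3}
There is $C_*=C_*(m)$ such that, for all $R\ge1$, $t\ge C_*\log 2R$ and $k>0$,
\[
\Pr{u_F(R,t)\ge k}\le Ce^{-ctk}.
\]
\end{theorem}

Thus every such zero costs a factor $e^{-ct}$, however many there are and however they cluster.

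\bigskip\par\noindent{\bf Outline of the proof.}

\medskip\par\noindent{\bf 1.} We start with polynomial systems. There, the product of the Jacobians over all zeroes is essentially the discriminant. By Berndtsson's complex Pr\'ekopa theorem, a negative Gaussian moment of a homogeneous polynomial is at most that of any vertex monomial of its Newton polytope. By the work of Gelfand, Kapranov and Zelevinsky, resultants and discriminants have vertex monomials with exponents bounded independently of the degree. For systems of degree $D$, this bounds a fixed negative moment of the product of the Jacobians by $e^{CD^{m+1}}$.

\medskip\par\noindent{\bf 2.} To see zeroes with $J^*_F\approx e^{-t}$, one has to keep the Taylor coefficients up to a degree $D$ proportional to $t$. Then $e^{CD^{m+1}}$ swamps the desired bound $e^{-ctk}$, unless $k$ is of order $D^m$. To remove this loss, we place about $D^m/k$ randomly translated $k$-point configurations inside one system of degree $2D$, and show that their Kac--Rice densities are almost supermultiplicative. The loss is then shared between the copies and becomes $e^{CDk}$. This is harmless if $D/t$ is small, and Theorem~\ref{thm3} follows.

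\medskip\par\noindent{\bf 3.} For $\alpha>2m$, Theorem~\ref{thm3} lets us replace $F$ by its Taylor polynomial. We add one more random polynomial, which is very small in $R\B$. Overcrowding makes the resultant of the $m+1$ polynomials small, and item 1 gives the exact constant.

\medskip\par\noindent{\bf 4.} For $\alpha\le2m$, we add to $F$ an independent noise of size $e^{-Ct}$ and average the number of zeroes over the noise. By Theorem~\ref{thm3}, this changes $n(R)$ by $\Lambda$ with probability at most $e^{-ct\Lambda}$. The averaged count is a mixed Monge--Amp\`ere mass with potentials of size $t$, so it differs from $R^{2m}$ by at most $CR^{2m-1}\sqrt t$. Taking $\sqrt t$ proportional to $\Lambda/R^{2m-1}$ gives the upper bound in (ii).

\medskip\par\noindent{\bf 5.} For $t$ of order $\log R$, the averaged count is close to a sum of bounded, locally dependent terms attached to the sphere. This gives (i). The strategy of cutting the boundary into almost independent pieces comes from \cite{NSV}. For the lower bound in (ii) we change the variances of the coefficients, as in \cite[Section~5]{NSV}, which builds on \cite{K}.

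\bigskip

Here is a heuristic comparison, which is not used below. In $\mathbb R^d$ with $d=2m$, moving $k$ points of a lattice with Gaussian perturbations into a small ball costs $k^{1+2/d}$. This agrees with the third piece of $\phi_m$. The Coulomb energy of a charge $k$ in a ball of radius $R$ is $k^2/R^{d-2}$, which gives the same exponent only for $d=2$. So in the overcrowding range, the analogy between random zeroes and the Coulomb gas is special to the plane.

\bigskip\par\noindent{\bf Convention about the constants and notation.}
The positive constants $c,C$ depend only on $m$, unless another parameter is indicated. Unnumbered constants may change from line to line, and numbered ones are fixed within a proof. We write $\cP_N$ for the space of polynomials on $\C^m$ of degree at most $N$, and $d_N=\binom{N+m}m$ for its dimension. The $\ell^2$ and $\ell^1$ norms of the coefficients are $\|p\|$ and $\|p\|_1$. On $\cP_N$, these two norms and $\sup_\B|p|$ agree up to factors $C^N$. A {\em standard polynomial} of degree $N$ has independent standard complex Gaussian coefficients.

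\section{Preliminaries}

\subsection{Shift invariance and growth}

For an entire map $H$, put $H^*(z)=|H(z)|e^{-|z|^2/2}$ and
\[
T_wH(z)=H(w+z)\,e^{-\langle z,w\rangle-|w|^2/2}.
\]
Then $(T_wH)^*(z)=H^*(w+z)$, and $J^*_{T_wH}(x-w)=J_H^*(x)$ at each zero $x$. Comparing covariances shows that $T_wF$ is again a G.E.M., and that each component $f$ of $F$ satisfies
\begin{equation}\label{cov}
\big|\Ex\,T_wf(z)\overline{T_{w'}f(z')}\big|=\exp\tfrac12\big(|z|^2+|z'|^2-|w+z-w'-z'|^2\big).
\end{equation}
Set $\M(H)=\sup_z H^*(z)/(1+|z|)$.

\begin{lemma}\label{lem-M}
For $s\ge1$, we have $\Pr{\M(F)>s}\le Ce^{-cs^2}$.
\end{lemma}

\begin{pf}
We have $\sup_\B F^*\le\sum_{j,\beta}|\zeta_{j,\beta}|/\sqrt{\beta!}$. By the convexity of $x\mapsto e^{x^2/2}$, this sum exceeds $s$ with probability at most $2e^{-cs^2}$. Cover $\C^m$ by unit balls centered at the points $w$ of a lattice. Using the shifts, we bound the probability in question by $\sum_w2e^{-cs^2(1+|w|)^2}$.
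\end{pf}

\subsection{Stable zeroes}

\begin{lemma}\label{lem-stable}
There is $a=a(m)\ge3$ with the following property. Let $t\ge1$, and let $H,\widetilde H\colon\C^m\to\C^m$ be entire. Let $x$ be a zero of $H$ such that $J_H^*(x)\ge e^{-t}$ and $H^*\le e^{3t}$ on $B(x,1)$. If $r\le e^{-at}$ and $(\widetilde H-H)^*\le r^2$ on $B(x,r)$, then $\widetilde H$ has exactly one zero in $B(x,r)$. In particular, $x$ is the only zero of $H$ in $B(x,e^{-at})$.
\end{lemma}

\begin{pf}
Applying $T_x$, we may assume that $x=0$. By Cauchy's estimates and Cramer's rule, $|H'(0)z|\ge ce^{-3mt}r$ for $|z|=r$. On the same sphere, $|\widetilde H(z)-H'(0)z|\le Ce^{3t}r^2$. For large $a$, Rouch\'e's theorem applies.
\end{pf}

\subsection{Kac--Rice densities}

Let $S=(x_1,\dots,x_k)$ be a tuple of distinct points. The {\em jet} of a holomorphic function $h$ on $S$ is the vector $(h(x_i),\nabla h(x_i))_{i\le k}\in\C^{(m+1)k}$. For a centered Gaussian analytic function $g$, let $\Gamma=\Gamma_g(S)$ be the covariance matrix of its jet, and let $K(\Gamma)$ be the block corresponding to the values. For the standard polynomial of degree $N$, we write $\Gamma_N(S)$.

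Let $G$ be the map whose components are $m$ independent copies of $g$. For $0\le\kappa\le1$, set
\[
\cN_\kappa(\Gamma)=\Ex\Big[\prod_{x\in S}|J_G(x)|^{2-\kappa}\,\Big|\,G=0\text{ on }S\Big],\qquad
\varrho_\kappa(\Gamma)=\frac{\cN_\kappa(\Gamma)}{\pi^{mk}(\det K(\Gamma))^m}\,.
\]
If $K(\Gamma)$ is singular, we put $\varrho_\kappa=0$. The weighted Kac--Rice formula \cite[Chapter~6]{AW} states that
\begin{equation}\label{KR}
\Ex\sum_{S\in\cG\cap\cZ_G^k}\ \prod_{x\in S}|J_G(x)|^{-\kappa}=\int_\cG\varrho_\kappa(\Gamma_g(S))\,dS
\end{equation}
for every Borel set $\cG$ of tuples on which $K$ is non-singular. By Sard's theorem applied to the constant term, all the Gaussian maps below almost surely have only simple zeroes.

\begin{lemma}\label{lem-KR}
Let $b\ge1$, and let $K(\Gamma)$ be non-singular. If $\Gamma\le b\Gamma'$, then $\cN_\kappa(\Gamma)\le b^{mk}\cN_\kappa(\Gamma')$. If also $\Gamma'\le b\Gamma$, then $\varrho_\kappa(\Gamma)\le b^{2mk}\varrho_\kappa(\Gamma')$.
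\end{lemma}

\begin{pf}
The conditional covariance of the gradients is a Schur complement, so it is monotone in $\Gamma$. As a function of the gradients, $\prod|J_G(x)|^{2-\kappa}$ is plurisubharmonic. Hence its mean can only grow when an independent centered complex Gaussian vector is added. It is also homogeneous of degree at most $2mk$. This gives the first statement. The second follows from $\det K(\Gamma')\le b^k\det K(\Gamma)$.
\end{pf}

Both $\cN_\kappa$ and $\varrho_\kappa$ factorize when $S$ splits into groups with independent jets.

\subsection{Resultants and Jacobians of polynomial systems}

For $P=(p_1,\dots,p_m)\in\cP_N^m$ and $p_0\in\cP_{N'}$, let $\Res(P,p_0)$ be the classical resultant of the homogenized polynomials. Let $\Res_\infty(P)$ be the resultant of the parts of degree $N$ of $p_1,\dots,p_m$. We call $P$ {\em generic} if $\Res_\infty(P)\ne0$ and its $N^m$ zeroes are distinct. The next three lemmas are proved in the Appendix.

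\begin{lemma}\label{lem-prod}
Let $P$ be generic, let $1\le N'\le mN$, and let $\|p_j\|_1\le M$ for $0\le j\le m$, where $M\ge1$. Then, for every set $S$ of zeroes of $P$,
\[
|\Res(P,p_0)|\le(2^NM)^{CN^m}\prod_{x\in S}|p_0(x)|\,.
\]
\end{lemma}

\begin{lemma}\label{lem-res}
Let $p_0,\dots,p_m\in\cP_N$ have independent centered complex Gaussian coefficients with variances $\sigma_{j,\beta}^2>0$. Then, for $0<s<2/m!$,
\[
\Ex|\Res(P,p_0)|^{-s}\le C(s)^{N^m}\prod_{j,\beta}\min(1,\sigma_{j,\beta})^{-2}.
\]
\end{lemma}

\begin{lemma}\label{lem-disc}
There is $\kappa=\kappa(m)\in(0,1)$ such that every system $P$ of $m$ independent standard polynomials of degree $N\ge2$ satisfies
\[
\Ex\prod_{x\in\cZ_P}\max\big(1,|J_P(x)|^{-\kappa}\big)\le e^{CN^{m+1}}.
\]
\end{lemma}

From now on, $\kappa$ has this value.

\subsection{Interpolation at zeroes}

Let $D\ge1$ be an integer and $0<\theta\le\theta_0$, where $\theta_0=\theta_0(m)\le2^{-8}$ is sufficiently small. We call a $k$-tuple $S$ of distinct points of $\theta\B$ {\em good} if every vector in $\C^{(m+1)k}$ with entries of modulus at most $1$ is the jet on $S$ of a holomorphic function bounded by $\theta^{-D/2}$ in $\B$. The good tuples form a set $\cG_k=\cG_k(\theta,D)$, which is Borel by Montel's theorem. The constants in Lemmas~\ref{lem-comp}--\ref{lem-rep} do not depend on $\theta$.

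\begin{lemma}\label{lem-comp}
Let $S\in\cG_k$. Then $\Gamma_D(S)\ge\theta^{2D}I$, and therefore $(m+1)k\le d_D$. Moreover, $\Gamma_g(S)\le C^D\,\Gamma_D(S)$ for every centered Gaussian analytic function $g$ with $\Ex|g|^2\le16^D$ in $\B$.
\end{lemma}

\begin{pf}
Let $h$ be holomorphic with $|h|\le1$ in $\B$, and let $p$ be its Taylor polynomial of degree $D$. The homogeneous part of $h$ of degree $j$ is bounded by $|z|^j$. Hence $\|p\|\le C^D$, and the entries of the jet of $h-p$ on $S$ are at most $4(2\theta)^D$. Since $S$ is good, this is also the jet of a function bounded in $\B$ by $4(2\sqrt\theta)^D\le\frac12$. Iterating, we find a polynomial in $\cP_D$ of norm at most $C^D$ with the same jet as $h$.

Write $g=\sum\zeta_ne_n$ with independent standard $\zeta_n$. The ellipsoid $\{\Gamma_g^{1/2}v\colon|v|\le1\}$ consists of the jets of the functions $\sum b_ne_n$ with $\sum|b_n|^2\le1$. These functions are bounded by $4^D$ in $\B$. So this ellipsoid lies in $C^D$ times the ellipsoid of $\Gamma_D$, which gives the last statement. Likewise, the unit ball of $\C^{(m+1)k}$ lies in $C^D\theta^{-D/2}\le\theta^{-D}$ times the ellipsoid of $\Gamma_D$. This gives the first statement.
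\end{pf}

The proof of the next lemma uses the classical Bezoutian determinant.

\begin{lemma}\label{lem-good}
There is $C_0=C_0(m)$ with the following property. Let $H\colon2\B\to\C^m$ be holomorphic with $|H|\le M$, where $M\ge1$ and $(C_0\theta)^DM^{6m+6}\le1$. Then $H$ has fewer than $d_D$ zeroes $x\in\theta\B$ with $|J_H(x)|\ge1/M$, and every tuple of distinct such zeroes is good.
\end{lemma}

\begin{pf}
Let $S$ consist of $k\le d_D$ such zeroes. For $x\in S$, write $H(z)=A_x(z)(z-x)$ with $A_x(z)=\int_0^1H'(x+s(z-x))\,ds$, and put $L_x=\det A_x/J_H(x)$. Then $L_x(x)=1$, the function $L_x$ vanishes at the other points of $S$, and $|L_x|\le CM^{m+1}$ in $\B$. The function
\[
\sum_{x\in S}L_x(z)^2\Big[\xi_x+\big(\eta_x-2\xi_x\nabla L_x(x)\big)\cdot(z-x)\Big]
\]
has the jet $(\xi_x,\eta_x)_{x\in S}$. If the entries of this jet are at most $1$, the function is bounded by $Cd_DM^{3m+3}\le\theta^{-D/2}$. So $S$ is good. By Lemma~\ref{lem-comp}, the case $k=d_D$ cannot occur.
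\end{pf}

\section{Few zeroes with small Jacobians}

\subsection{Many configurations in one polynomial system}

The next lemma is the central step of the proof.

\begin{lemma}\label{lem-rep}
For all $D,k\ge1$, we have $\displaystyle\int_{\cG_k}\varrho_\kappa(\Gamma_D(S))\,dS\le C^{Dk}$.
\end{lemma}

\begin{pf}
Denote the integral by $\mathcal I$, and put $q=\lfloor d_D/((m+1)k)\rfloor$. If $q=0$, then $\cG_k$ is empty by Lemma~\ref{lem-comp}. Otherwise,
\begin{equation}\label{qk}
qk\ge cD^m .
\end{equation}
Take $S_1,\dots,S_q\in\cG_k$ and $w_1,\dots,w_q\in\frac14\B$. Form the $qk$-tuple $T=(S_1+w_1,\dots,S_q+w_q)$.

\smallskip\noindent{\bf (i) Separating polynomials.}
Let $\gamma_i$ be the maximum of $\prod_{x\in S_i}|g(x+w_i)|$ over all $g\in\cP_D$ with $\|g\|=1$ whose jets on $S_l+w_l$ vanish for all $l\ne i$. Such polynomials exist, since $(q-1)(m+1)k<d_D$. The set of them does not depend on $w_i$.

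For $g\in\cP_D$ with $\|g\|=1$, the function $D^{-1}\log|g|$ is plurisubharmonic. It is at most $\log^+|z|+C$, and its supremum over $\B$ is at least $-C$. Hence these functions form a bounded subset of $L^1(\B)$. Let $\Ex_w$ denote averaging over independent $w_1,\dots,w_q$, uniformly distributed in $\frac14\B$. Averaging first over $w_i$, we get $\Ex_w\log\gamma_i\ge-CDk$. By Jensen's inequality,
\begin{equation}\label{gam}
\Ex_w\prod_i\gamma_i^{m(2-\kappa)}\ge C^{-Dkq}.
\end{equation}

\smallskip\noindent{\bf (ii) Supermultiplicativity.}
We claim that
\begin{equation}\label{super}
\varrho_\kappa(\Gamma_{2D}(T))\ge C^{-Dkq}\prod_i\gamma_i^{m(2-\kappa)}\varrho_\kappa(\Gamma_D(S_i)).
\end{equation}
We may assume that all $\gamma_i$ are positive. Then the points of $T$ are distinct. Let $g_i$ be the extremal polynomials, let $p_1,\dots,p_q$ be independent standard polynomials of degree $D$, and set
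\[
h(z)=\sum_ig_i(z)\,p_i(z-w_i).
\]
This is a Gaussian vector in $\cP_{2D}$ with $\Ex\|h\|^2\le C^D$. Hence $\Gamma_h(T)\le C^D\Gamma_{2D}(T)$.

Only the $i$-th term contributes to the jet of $h$ on $S_i+w_i$. So these $q$ jets are independent, and $K(\Gamma_h(T))$ is non-singular. If $h$ vanishes at $x+w_i$, where $x\in S_i$, then $p_i(x)=0$ and $\nabla h(x+w_i)=g_i(x+w_i)\nabla p_i(x)$. By Lemma~\ref{lem-KR},
\[
C^{Dkq}\cN_\kappa(\Gamma_{2D}(T))\ge\cN_\kappa(\Gamma_h(T))=\prod_i\gamma_i^{m(2-\kappa)}\cN_\kappa(\Gamma_D(S_i)).
\]

Now consider the denominator of $\varrho_\kappa$. The determinant of a positive definite matrix is at most the product of the determinants of its diagonal blocks. The standard polynomial of degree $2D$, translated by $w_i$, has variance at most $16^D$ in $\B$. So Lemma~\ref{lem-comp} gives
\begin{multline*}
0<\det K(\Gamma_{2D}(T))\le\prod_i\det K(\Gamma_{2D}(S_i+w_i))\\
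\le C^{Dkq}\prod_i\det K(\Gamma_D(S_i)).
\end{multline*}
This proves \eqref{super}.

\smallskip\noindent{\bf (iii) Integration.}
Average \eqref{super} over $w$, use \eqref{gam}, and integrate over $(S_1,\dots,S_q)\in\cG_k^q$. For fixed $w$, the map $(S_1,\dots,S_q)\mapsto T$ is a translation. A generic system of degree $2D$ has at most $(2D)^{mqk}$ tuples of $qk$ zeroes. Hence, by \eqref{KR} and Lemma~\ref{lem-disc},
\[
C^{-Dkq}\,\mathcal I^q\le\int\varrho_\kappa(\Gamma_{2D}(T))\,dT\le(2D)^{mqk}e^{CD^{m+1}}.
\]
By \eqref{qk}, the right-hand side is at most $C^{Dkq}$. It remains to take the $q$-th root.
\end{pf}

\subsection{One level of degeneracy}

Let $u'(t)$ be the number of zeroes of $F$ in $R\B$ with $e^{-2t}<J_F^*\le e^{-t}$.

\begin{lemma}\label{lem-level}
Let $R\ge1$ and $t\ge C_*\log2R$, where $C_*$ is sufficiently large.

{\rm(a)} If $\M(F)\le e^t$, then $F$ has at most $C(R^2t)^m$ zeroes in $R\B$ with $J_F^*>e^{-2t}$.

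{\rm(b)} For every $k>0$, we have $\Pr{u'(t)\ge k,\ \M(F)\le e^t}\le e^{-ctk}$.
\end{lemma}

\begin{pf}
We choose a small $\eta$, a small $\theta$, a large $L$ and a large $C_*$, in this order and depending only on $m$. Put $D=\lceil\eta t\rceil\le2\eta t$.

Take a maximal $\theta\sqrt D$-separated set of points $w$ in $R\B$. The balls $B(w,\theta\sqrt D)$ cover $R\B$. Split the centers into $n_0=n_0(\theta,L)$ classes, each of which is $L\sqrt D$-separated. Each class has at most $(3R)^{2m}$ points.

Put $H_w(z)=(T_wF)(\sqrt D\,z)$, and suppose that $\M(F)\le e^t$. Then, in $2\B$,
\[
|H_w|\le e^{2D+t}(1+R+2\sqrt D)\le e^{2t}.
\]
If $x=w+\sqrt D\,z$ is a zero of $F$ and $|z|<\theta$, then
\begin{equation}\label{JJ}
J_F^*(x)\le|J_{H_w}(z)|\le C^DJ_F^*(x).
\end{equation}
Since $t\le D/\eta$, we can choose $\theta=\theta(\eta)$ so that Lemma~\ref{lem-good} applies with $M=e^{2t}$. Then each ball contains fewer than $d_D$ zeroes with $J_F^*>e^{-2t}$, and these zeroes give good tuples. This proves (a).

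For (b), fix a class $w_1,\dots,w_n$ and a positive integer $k$. Let $k_1+\dots+k_n=k$, and let $S_i\in\cG_{k_i}$; indices with $k_i=0$ are ignored. Let $\Gamma$ be the joint covariance of the jets of the first components of the maps $H_{w_i}$ on the tuples $S_i$.

The Taylor coefficients of such a component are independent, with variances $D^{|\beta|}/\beta!$. These are at least $1$ for $|\beta|\le D$, and the variance of the component in $\B$ is at most $e^D$. By Lemma~\ref{lem-comp}, the diagonal blocks $\Gamma^{(i)}$ of $\Gamma$ satisfy
\[
\theta^{2D}I\le\Gamma_D(S_i)\le\Gamma^{(i)}\le C^D\Gamma_D(S_i).
\]
The blocks have size at most $d_D$. By \eqref{cov} and Cauchy's estimates, the norm of the off-diagonal part of $\Gamma$ is at most
\[
C^D\max_i\sum_{l\ne i}e^{-|w_i-w_l|^2/8}\le C^De^{-L^2D/16}\le\tfrac12\theta^{2D},
\]
if $L=L(\theta)$ is large. So Lemma~\ref{lem-KR} gives
\[
\varrho_\kappa(\Gamma)\le C^{Dk}\prod_i\varrho_\kappa(\Gamma_D(S_i)).
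\]

Suppose that $\M(F)\le e^t$ and that the balls of our class contain $k$ zeroes counted by $u'(t)$. These zeroes give good tuples $S_i$ for one of at most $n^k$ choices of $(k_i)$. By \eqref{JJ}, the product of $|J_{H_{w_i}}|^{-\kappa}$ over these tuples is at least $(C^{-D}e^t)^{\kappa k}$. Apply \eqref{KR} on the disjoint union of $n$ copies of $\B$, then Lemma~\ref{lem-rep} and Markov's inequality. The probability of this event is at most
\[
\big((3R)^{2m}\,C_1^D\,e^{-\kappa t}\big)^k,
\]
where $C_1$ does not depend on $\eta$, $\theta$ or $L$. Choose $\eta$ so that $C_1^{2\eta}\le e^{\kappa/4}$. For large $C_*$, the bound is then at most $e^{-\kappa tk/2}$.

If $u'(t)\ge k$, then the balls of some class contain at least $k/n_0$ of these zeroes. So the probability in (b) is at most $n_0e^{-\kappa tk/(2n_0)}\le e^{-ctk}$. For non-integer $k$, round it up.
\end{pf}

\subsection{Proof of Theorem~\ref{thm3}}

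Almost surely, $u_F(R,t)=\sum_{j\ge0}u'(2^jt)$. If this sum is at least $k$, then $u'(2^jt)\ge\frac142^{-j/2}k$ for some $j$. We may assume that $k\ge1$. By Lemma~\ref{lem-level}(b),
\begin{equation}\label{restr}
\Pr{u_F(R,t)\ge k,\ \M(F)\le e^t}\le\sum_{j\ge0}e^{-c2^{j/2}tk}\le Ce^{-ctk}.
\end{equation}
For $k\le e^t$, Lemma~\ref{lem-M} gives $\Pr{\M(F)>e^t}\le Ce^{-ctk}$, and the theorem follows.

Now let $k\ge(2R)^{C_*}$, and put $t'=\log k$. If $\M(F)\le k$, then Lemma~\ref{lem-level}(a) gives
\[
n(R)\le u_F(R,t')+C(R^2t')^m\le u_F(R,t')+k/2\,.
\]
So \eqref{restr} at the level $t'$ and Lemma~\ref{lem-M} give
\begin{equation}\label{crude}
\Pr{n(R)\ge k}\le Ce^{-ck\log k},\qquad k\ge(2R)^{C_*}.
\end{equation}
Since $u_F(R,t)\le n(R)$, this covers the case $k>e^t$. \hfill$\Box$

\section{Proof of Theorem~\ref{thm2}: the range $\alpha>2m$}

For an integer $D\ge R^2$, put
\[
r=\frac R{\sqrt D}\,,\qquad\sigma_\beta=\sqrt{\frac{D^{|\beta|}}{\beta!}}\,,\qquad
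W=\sum_\beta(D-|\beta|)_+=\binom{D+m}{m+1}.
\]
Thus $f_j(\sqrt D\,z)=\sum_\beta\zeta_{j,\beta}\sigma_\beta z^\beta$. To prove (iii), we take $D=\lceil k^{1/m}\rceil$ and $\lambda=\log(1/r)$. Then $\lambda\to\infty$, $\lambda\le\log D$, $2m\lambda\sim\log(k/R^{2m})$ and $W\sim D^{m+1}/(m+1)!$. We have to show that
\begin{equation}\label{goal}
\log\Pr{n(R)\ge k}\sim-\frac{2m}{(m+1)!}\,\lambda D^{m+1}.
\end{equation}

\subsection{The lower bound}

It is contained in the following lemma.

\begin{lemma}\label{lem-over}
For $R\ge1$ and every integer $D\ge R^2$,
\[
\Pr{n(R)\ge D^m}\ge e^{-CD^{m+1}}r^{2mW}.
\]
\end{lemma}

\begin{pf}
By the Cauchy--Schwarz inequality, $\sum_\beta4^{|\beta|}\sigma_\beta\le C_1^D$. Choose $C_2\ge1$ with $2^{-C_2}C_1\le\frac14$, and put $r_1=r/\sqrt m$. For each $j$, impose the following conditions:
\begin{itemize}
\item $|\zeta_{j,\beta}|\ge1$ for the index $\beta$ with $z^\beta=z_j^D$;
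\item $|\zeta_{j,\beta}|\le\frac14C_1^{-D}r_1^{(D-|\beta|)_+}$ for the other $\beta$ with $|\beta|\le C_2D$;
\item $|\zeta_{j,\beta}|\le2^{|\beta|}$ for $|\beta|>C_2D$.
\end{itemize}
They hold with probability at least $e^{-CD^{m+1}}r^{2mW}$. Under them, the term with $z_j^D$ in $f_j(\sqrt D\,z)$ has modulus at least $r_1^D$ when $|z_j|=r_1$. The other terms add up to at most $\frac12r_1^D$ on the closed polydisk of radius $r_1$. By Rouch\'e's theorem, $F(\sqrt D\,z)$ has $D^m$ zeroes in the open polydisk, which lies in $r\B$.
\end{pf}

\subsection{The upper bound}

Fix a small $\delta>0$. In this subsection, the constants may depend on $\delta$. Put $t=C_1\lambda D$. If $C_1$ is large, then by Theorem~\ref{thm3} and Lemma~\ref{lem-M}, the events $\{u_F(R,t)\ge\delta k\}$ and $\{\M(F)>e^t\}$ have probability at most $Ce^{-2\lambda D^{m+1}}$. This is negligible in \eqref{goal}, so we discard them.

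Suppose that $n(R)\ge k$. Then at least $(1-\delta)k$ zeroes in $R\B$ have $J_F^*>e^{-t}$. Let $F_N$ be the Taylor polynomial of $F$ of degree $N=C_2D$, where $C_2$ is a large integer. Since $|F|\le e^{2t}$ in $\sqrt D\,\B$, we have
\[
|F-F_N|\le e^{2t}(2r)^N\le e^{-4at}\qquad\text{in }2R\B\,.
\]
Apply Lemma~\ref{lem-stable} with the radius $e^{-2at}$. It shows that the system $P(z)=F_N(\sqrt D\,z)$ has at least $(1-\delta)k$ distinct zeroes in $2r\B$.

Take new independent standard Gaussian variables $\zeta_{0,\beta}$, and put
\[
p_0(z)=\sum_{|\beta|\le N}\zeta_{0,\beta}\,r^{(D-|\beta|)_+}z^\beta .
\]
We also discard the event that $|\zeta_{j,\beta}|>e^D$ for some $0\le j\le m$ and $|\beta|\le N$. Its probability is at most $CD^m\exp(-e^{2D})$. Then $|p_0|\le C^Dr^D$ in $2r\B$. Note that $C^{-D}\le\sigma_\beta\le C^D$ for $|\beta|\le N$. So Lemma~\ref{lem-prod} gives
\begin{equation}\label{smallres}
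|\Res(P,p_0)|\le e^{CD^{m+1}}r^{(1-\delta)kD}.
\end{equation}
On the other hand, Lemma~\ref{lem-res} with $s=2(1-\delta)/m!$ gives
\[
\Ex|\Res(P,p_0)|^{-s}\le e^{CD^{m+1}}r^{-2W}.
\]
By Markov's inequality, the logarithm of the probability of \eqref{smallres} is at most
\[
-2\lambda D^{m+1}\Big(\frac{(1-\delta)^2}{m!}-\frac1{(m+1)!}+o(1)\Big).
\]
Letting $\delta\to0$, we obtain \eqref{goal}. This proves (iii). \hfill$\Box$

\section{The upper bound for $2m-1<\alpha\le2m$}\label{sect5}

In this section, $R$ is large, and $t\ge C^*\log R$ with a sufficiently large $C^*=C^*(m)$. Fix functions $0\le\chi_-\le\mathbf 1_{R\B}\le\chi_+\le1$ with Lipschitz constant $e^t$ that coincide with $\mathbf 1_{R\B}$ outside the shell $\big||z|-R\big|\le e^{-t}$. Let $\chi$ be either of them, and write $n_H(\chi)=\sum_{x\in\cZ_H}\chi(x)$. Let $G$ be a G.E.M. independent of $F$. Put
\[
\eps=e^{-5at},\qquad X(\chi)=\Ex\big[\,n_{F+\eps G}(\chi)\,\big|\,F\,\big].
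\]

\subsection{Adding a small noise}

\begin{lemma}\label{lem-noise}
For every $k>0$, we have $\Pr{|n_F(\chi)-X(\chi)|>1+k}\le Ce^{-ctk}$.
\end{lemma}

\begin{pf}
The map $\widetilde F=(F+\eps G)/\sqrt{1+\eps^2}$ is a G.E.M. Put $Y=|n_F(\chi)-n_{\widetilde F}(\chi)|$ and $r=e^{-2at}$. Suppose first that $\M(F)$, $\M(G)$ and $\M(\widetilde F)$ are at most $e^t$. Then $F^*,\widetilde F^*\le e^{3t}$ and $(\widetilde F-F)^*\le\eps e^{3t}\le r^2$ in $3R\B$.

Call a zero of $F$ or $\widetilde F$ {\em stable} if it lies in $2R\B$ and has $J^*>e^{-t}$. By Lemma~\ref{lem-stable}, if $x$ is stable, then each of the two maps has exactly one zero in $B(x,2r)$, and this zero lies in $B(x,r)$. Pair a zero of $F$ with a zero of $\widetilde F$ if they are closer than $r$ and at least one of them is stable. These pairs are disjoint and contain all the stable zeroes. By Lemma~\ref{lem-level}(a), there are at most $e^t$ pairs. Each contributes at most $e^tr$ to $Y$. Hence
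\[
Y\le1+u_F(2R,t)+u_{\widetilde F}(2R,t).
\]

By Theorem~\ref{thm3} and Lemma~\ref{lem-M}, we get $\Pr{Y>1+k}\le Ce^{-ctk}$ for $k\le2e^t$. For larger $k$, the same bound follows from \eqref{crude}, applied to $F$ and $\widetilde F$ in $2R\B$. Thus $\Ex e^{ct(Y-1)}\le C$. Since $|n_F(\chi)-X(\chi)|\le\Ex[Y\,|\,F]$, the lemma follows from Jensen's inequality.
\end{pf}

\subsection{The averaged count as a sum over the boundary}

Put $\ell=\sqrt t$, and assume that $\ell\le R/10$. Tile $\C^m$ by cubes $Q$ of diameter $\ell$ with centers $w_Q$. Keep only the cubes that meet the shell $\big||z|-R\big|\le\ell$. There are at most $C(R/\ell)^{2m-1}$ of them. Let $B_Q=B(w_Q,2\ell)$.

\begin{lemma}\label{lem-sum}
There are real functionals $Y_Q$ on entire maps such that
\[
\Big|X(\chi)-R^{2m}-\sum_QY_Q(F)\Big|\le1 .
\]
Moreover, if $H^*,\widetilde H^*\le e^{3t}$ on $B_Q$, then
\[
|Y_Q(H)|\le C\ell^{2m},\qquad|Y_Q(H)-Y_Q(\widetilde H)|\le e^{Ct}\sup_{B_Q}(H-\widetilde H)^*.
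\]
\end{lemma}

\begin{pf}
Let $dd^c=\frac i{2\pi}\partial\bar\partial$ and $\omega=dd^c|z|^2$, so that $\int_{R\B}\omega^m=R^{2m}$. For an entire map $H=(h_1,\dots,h_m)$, set
\[
v_j=V\big(\eps^{-2}|h_j|^2e^{-|z|^2}\big),\qquad V(s)=\int_0^s\frac{1-e^{-y}}y\,dy,\qquad\omega_j=\omega+dd^cv_j .
\]
Fix a point $x$ and put $g=T_xh_j$. Since $sV'(s)=1-e^{-s}$, differentiation gives
\begin{equation}\label{omj}
\omega_j(x)=e^{-|g(0)|^2/\eps^2}\Big(\omega+\frac i{2\pi\eps^2}\,dg(0)\wedge\overline{dg(0)}\Big)\ge0 .
\end{equation}
The values and the first derivatives of the components of $T_xG$ at the origin are independent standard Gaussian variables. Also, the form $\bigwedge_j\frac i2\,dg_j\wedge\overline{dg_j}$ is the Lebesgue measure multiplied by the squared modulus of the Jacobian of $(g_1,\dots,g_m)$. So the Kac--Rice formula and \eqref{omj} show that the mean counting measure of the zeroes of $H+\eps G$ is $\omega_1\wedge\dots\wedge\omega_m$.

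Choose a smooth function $0\le\psi\le1$ that equals $1$ on $(R-\ell)\B$, vanishes outside $R\B$, and has second derivatives bounded by $C\ell^{-2}$. Let $Y_Q(H)$ be the integral over $Q$ of the form
\[
(\chi-\psi)\big(\omega_1\wedge\dots\wedge\omega_m-\omega^m\big)+\sum_{j=1}^mv_j\,dd^c\psi\wedge\omega_1\wedge\dots\wedge\omega_{j-1}\wedge\omega^{m-j}.
\]
This form vanishes outside our cubes. Integrating by parts and telescoping, we get $\sum_QY_Q(F)=X(\chi)-\int\chi\,\omega^m$. The last integral differs from $R^{2m}$ by less than $1$.

If $H^*\le e^{3t}$ on $B_Q$, then $0\le v_j\le C\ell^2$ there, because $V(s)\le1+\log^+s$. So $|z-w_Q|^2+v_j$ is a plurisubharmonic potential of $\omega_j$, bounded by $C\ell^2$ on $B_Q$. The Chern--Levine--Nirenberg inequality \cite[Chapter~III, \S3]{D} states that, for plurisubharmonic $U_1,\dots,U_m$ on a ball, the mass of $\bigwedge_jdd^cU_j$ on the concentric ball of half the radius is at most $C\prod_j\sup|U_j|$. Hence every product of $m$ factors chosen among $\omega,\omega_1,\dots,\omega_m$ has mass at most $C\ell^{2m}$ on $Q$. Since $-C\omega\le v_j\,dd^c\psi\le C\omega$, we get $|Y_Q(H)|\le C\ell^{2m}$.

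Finally, by \eqref{omj}, the integrand at $x$ is a function of the jet of $T_xH$ at the origin. On jets of size at most $Ce^{3t}$, its Lipschitz constant is at most $e^{Ct}$. Cauchy's estimates give the last inequality of the lemma.
\end{pf}

\subsection{Proof of Theorem~\ref{thm2}: the upper bound in (ii)}

Take $\ell=c_1\Lambda/R^{2m-1}$ with a small $c_1$, and $t=\ell^2$. For large $R$, this $t$ meets the assumptions of this section. If $\M(F)\le e^t$, then Lemma~\ref{lem-sum} gives
\[
|X(\chi_\pm)-R^{2m}|\le CR^{2m-1}\ell\le\Lambda/2\,.
\]
We have $n_F(\chi_-)\le n(R)\le n_F(\chi_+)$. Hence, by Lemmas~\ref{lem-noise} and~\ref{lem-M},
\[
\Pr{|n(R)-R^{2m}|>\Lambda}\le Ce^{-ct\Lambda}+C\exp(-ce^{2t})\le e^{-c\Lambda^3/R^{4m-2}}.
\]
\hfill$\Box$

\section{The lower bound for $2m-1<\alpha\le2m$}

\subsection{Changing the variances}

Let $b=(b_j)_{j\ge0}$ be a sequence in $(0,1]$ with $b_j=1$ for all large $j$. Let $\mathbb P_b$ be the law under which the coefficients $\zeta_{i,\beta}$ are independent centered complex Gaussian variables of variance $b_{|\beta|}$. By the Edelman--Kostlan formula \cite{EK}, the mean counting measure of $\cZ_F$ under $\mathbb P_b$ is $\big(dd^c\log\sum_jb_j|z|^{2j}/j!\big)^m$. For a radial function $U(|z|^2)$, the mass of $(dd^cU)^m$ in $R\B$ is $(R^2U'(R^2))^m$. Therefore,
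\begin{equation}\label{mean}
\Ex_bn(R)=\mu_b^m,\qquad\mu_b=\frac{\Ex\,[\xi b_\xi]}{\Ex\,[b_\xi]}\,,
\end{equation}
where $\xi$ is a Poisson variable with mean $R^2$. A direct integration gives
\begin{equation}\label{dens}
\Ex\Big(\frac{d\mathbb P_b}{d\mathbb P}\Big)^2=\prod_\beta\big(b_{|\beta|}(2-b_{|\beta|})\big)^{-m}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm2}: the lower bound in (ii)}

If $\Lambda\ge R^{2m}/4$, apply Lemma~\ref{lem-over} with $D=\lceil3R^2\rceil$. Otherwise, put $s=4\Lambda/R^{2m-2}$, so that $R\le s\le R^2$. Let $L$ be a large constant. Set $b_j=e^{-Ls^2/R^2}$ for $R^2-s<j\le R^2+Ls$, and $b_j=1$ for the other $j$.

The usual bounds for the Poisson law give
\[
\Pr{\xi\le R^2-s}\ge e^{-C_1s^2/R^2},\qquad\Pr{\xi\ge R^2+y}\le e^{-ys/(4R^2)}\quad(y\ge s).
\]
Hence, for large $L$,
\[
\Ex\big[(\xi-R^2+\tfrac s2)\,b_\xi\big]\le-\tfrac s2\,e^{-C_1s^2/R^2}+CLs\,e^{-Ls^2/(4R^2)}<0 .
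\]
So $\mu_b\le R^2-s/2$, and \eqref{mean} gives $\Ex_bn(R)\le R^{2m}-2\Lambda$. Since $n(R)\ge0$, the event $E=\{n(R)<R^{2m}-\Lambda\}$ satisfies $\mathbb P_b(E)\ge\Lambda/R^{2m}\ge1/R$.

We have changed the variances of at most $CsR^{2m-2}$ coefficients. By the Cauchy--Schwarz inequality and \eqref{dens},
\[
\mathbb P(E)\ge\mathbb P_b(E)^2\exp\big(-Cs^3R^{2m-4}\big)\ge e^{-C\Lambda^3/R^{4m-2}}.
\]
This completes the proof of (ii). \hfill$\Box$

\section{The range $m-\frac12<\alpha<2m-1$}

\subsection{Approximation by locally dependent sums}

A {\em dependency graph} for a family of random variables is a graph on the index set such that any two disjoint subfamilies with no edge between them are independent.

\begin{lemma}\label{lem-loc}
For large $R$, there are random variables $\Sigma_+$ and $\Sigma_-$ with the following properties.

{\rm(a)} Each is a sum of at most $CR^{2m-1}$ terms, which are bounded by $C\log^mR$ and have a dependency graph of degree at most $C$.

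{\rm(b)} $\Ex\,(n(R)-R^{2m}-\Sigma_\pm)^2\le C$.

{\rm(c)} For $0<k\le R^{2m}$, with probability at least $1-Ce^{-k}$,
\[
\Sigma_--k\le n(R)-R^{2m}\le\Sigma_++k\,.
\]
\end{lemma}

\begin{pf}
We use Section~\ref{sect5} with $t=C_1\log R$, where $C_1$ is large. Represent $F$ by a $\C^m$-valued complex white noise $\mathcal W$ on $\C^m$:
\[
F(z)=\pi^{-m/2}\int e^{\langle z,y\rangle-|y|^2/2}\,d\mathcal W(y).
\]
Let $F_Q$ be the same integral over $B(w_Q,L\ell)$, where $L$ is a large constant. For $z\in B(w_Q,3\ell)$,
\[
\Ex\,(F-F_Q)^*(z)^2=\frac m{\pi^m}\int_{|y-w_Q|>L\ell}e^{-|z-y|^2}dy\le Ce^{-L^2t/8}.
\]
By the mean value inequality, the square of $\sup_{B_Q}(F-F_Q)^*$ is at most $C$ times the integral of $((F-F_Q)^*)^2$ over $B(w_Q,3\ell)$. This integral is a non-negative Hermitian form in complex Gaussian variables. So it exceeds $s$ times its mean with probability at most $2e^{-s/2}$.

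Let $\Omega$ be the event that $\M(F)\le e^t$ and that $(F-F_Q)^*\le e^{-L^2t/32}$ on $B_Q$ for all $Q$. For large $L$ and $C_1$, we get $\mathbb P(\Omega^c)\le\exp(-R^{4m})$. For $\chi=\chi_\pm$, put
\[
\Sigma_\pm=\sum_QY_Q(F_Q)\,\mathbf 1\{F_Q^*\le e^{3t}\text{ on }B_Q\}.
\]
Join two cubes by an edge if their balls $B(w_Q,L\ell)$ meet. Then (a) follows from Lemma~\ref{lem-sum}. For large $L$, the same lemma gives $|X(\chi_\pm)-R^{2m}-\Sigma_\pm|\le2$ on $\Omega$. Together with Lemma~\ref{lem-noise}, this proves (c).

By \eqref{crude}, we have $\Ex\,n(2R)^4\le R^C$. So $\Omega^c$ contributes a negligible amount to the second moment of $n_F(\chi_\pm)-R^{2m}-\Sigma_\pm$, and this moment is bounded by Lemma~\ref{lem-noise}. It remains to estimate $Z=n_F(\chi_+)-n_F(\chi_-)\ge0$. Since $\Ex Z\le CR^{2m}e^{-t}$, we get $\Ex Z^2\le(\Ex Z\cdot\Ex Z^3)^{1/2}\le1$ for large $C_1$. This proves (b).
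\end{pf}

\subsection{The variance}

Let $\rho$ be the intensity of $\cZ_F$, and let $\rho^2+h(x-y)$ be its two-point function. By \eqref{crude}, $h$ is locally integrable. By \eqref{cov}, the joint covariance of the jets of $T_xf_1$ and $T_yf_1$ at the origin is $I+O(e^{-|x-y|^2/8})$. So \eqref{KR} and Lemma~\ref{lem-KR}, with the exponent $0$ in place of $\kappa$, give $h(x)=O(e^{-|x|^2/8})$ at infinity. By dominated convergence,
\begin{multline*}
\Var n(R)=\rho\Vol(R\B)+\int h(x)\Vol\big(R\B\cap(R\B+x)\big)\,dx\\
=\nu'R^{2m}+(\nu+o(1))R^{2m-1}
\end{multline*}
with some constants $\nu'$ and $\nu$. Parts (a) and (b) of Lemma~\ref{lem-loc} give $\Var n(R)\le CR^{2m-1}\log^{2m}R$. Hence $\nu'=0$.

To see that $\nu>0$, take $b_j=1-\delta$ for $R^2<j\le R^2+R$, and $b_j=1$ for the other $j$. Then $\mu_b\le R^2-c\delta R$. By \eqref{mean}, \eqref{dens} and the Cauchy--Schwarz inequality,
\[
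(c\delta R^{2m-1})^2\le\big(\Ex_bn(R)-\Ex n(R)\big)^2\le\Var n(R)\,\big((1-\delta^2)^{-CR^{2m-1}}-1\big).
\]
Letting $\delta\to0$, we get $\Var n(R)\ge cR^{2m-1}$.

\subsection{Proof of Theorem~\ref{thm2}: part (i)}

We use a bound of F\'eray, M\'eliot and Nikeghbali \cite[Chapter~9]{FMN}. If $n$ random variables are bounded by $A$ and have a dependency graph of degree less than $d$, then the $j$-th cumulant of their sum has modulus at most $2^{j-1}j^{j-2}nd^{j-1}A^j$.

By Lemma~\ref{lem-loc}(b), we have $\Ex\Sigma_\pm=O(1)$ and $\Var\Sigma_\pm\sim\nu R^{2m-1}$. Summing the cumulant series, we get, for real $\lambda$ with $|\lambda|\log^mR\le c$,
\[
\log\Ex e^{\lambda\Sigma_\pm}=\tfrac12\lambda^2\Var\Sigma_\pm+O\big(|\lambda|+|\lambda|^3R^{2m-1}\log^{3m}R\big).
\]
Put $\Lambda=R^\alpha$ and $v=\Lambda^2/(\nu R^{2m-1})$. Then $v\to\infty$, while $v/\Lambda$ tends to $0$ as a power of $R$. Taking $\lambda=sv/\Lambda$, we get
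\[
v^{-1}\log\Ex\,e^{sv\Sigma_\pm/\Lambda}\to s^2/2\qquad\text{for every real }s .
\]
By the G\"artner--Ellis theorem, for every $y>0$, each of the four events $\{\Sigma_\pm>y\Lambda\}$, $\{\Sigma_\pm<-y\Lambda\}$ has probability $e^{-(y^2/2+o(1))v}$.

Now apply Lemma~\ref{lem-loc}(c) with $k=\delta\Lambda$. The exceptional probability $Ce^{-\delta\Lambda}$ is negligible, since $v=o(\Lambda)$. Taking $y=1\pm\delta$ and letting $\delta\to0$, we obtain (i). This completes the proofs of Theorems~\ref{thm2} and~\ref{thm1}. \hfill$\Box$

\section*{Appendix: Negative moments of resultants and discriminants. Proofs of Lemmas~\ref{lem-prod}--\ref{lem-disc}}
\renewcommand{\thesubsection}{A-\arabic{subsection}}
\setcounter{subsection}{0}

\subsection{Comparison with a vertex monomial}

A {\em vertex monomial} of a polynomial is a term whose exponent is a vertex of its Newton polytope. Estimating an integrability exponent by degenerating to such a term is a familiar use of the semicontinuity theorem of Demailly and Koll\'ar \cite{DK}. We need a version that loses nothing in high dimension. It is a direct consequence of the following theorem of Berndtsson \cite{B1,B2}.

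\smallskip
{\em Let $\Psi(\tau,\zeta)$ be plurisubharmonic on $\C\times\C^n$, with $\Psi(\tau,e^{i\vartheta}\zeta)=\Psi(\tau,\zeta)$ for all real $\vartheta$. Then $-\log\int_{\C^n}e^{-\Psi(\tau,\zeta)}d\zeta$ is subharmonic in $\tau$ or identically $-\infty$.}

\begin{claim}\label{cl-vertex}
Let $A$ be a homogeneous polynomial on $\C^n$, and let $A_0$ be a vertex monomial of $A$. Let $\zeta$ be a standard complex Gaussian vector. Then $\Ex|A(\zeta)|^{-s}\le\Ex|A_0(\zeta)|^{-s}$ for every $s>0$.
\end{claim}

\begin{pf}
Let $e$ be the exponent of $A_0$. Choose $w\in\Z^n$ such that $e$ is the only minimum of $\langle w,\cdot\rangle$ on the Newton polytope. Then
\[
A_\tau(\zeta)=\tau^{-\langle w,e\rangle}A(\tau^{w_1}\zeta_1,\dots,\tau^{w_n}\zeta_n)
\]
is a polynomial in $(\tau,\zeta)$, homogeneous in $\zeta$. It equals $A$ at $\tau=1$ and $A_0$ at $\tau=0$. For $\delta>0$, apply Berndtsson's theorem to $\Psi=|\zeta|^2+\frac s2\log(|A_\tau(\zeta)|^2+\delta)$. It shows that $-\log\Ex(|A_\tau|^2+\delta)^{-s/2}$ is subharmonic in $\tau$. Rotating the coordinates $\zeta_i$ shows that this function depends only on $|\tau|$. So its value at $1$ is at least its value at $0$. Now let $\delta\to0$.
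\end{pf}

Recall that $\Ex|\zeta_i|^{-y}$ is finite and increasing for $0\le y<2$. So we look for vertex monomials with small exponents.

\subsection{A triangulation}

Let $\mathcal A=\{\beta\in\Z_+^m\colon|\beta|\le N\}$. In the coordinates $y_i=\beta_1+\dots+\beta_i$, with $y_0=0$, its convex hull is the simplex $0\le y_1\le\dots\le y_m\le N$. The hyperplanes $y_j-y_i\in\Z$, where $0\le i<j\le m$, cut this simplex into the Freudenthal triangulation $\mathcal T$. Each simplex of $\mathcal T$ has vertices $y^0,\dots,y^m$, where the differences $y^i-y^{i-1}$ are the coordinate vectors in some order. In particular, its volume is $1$, in the normalization in which the unit simplex has volume $1$.

A subdivision is called {\em coherent} if its cells are the domains of linearity of a convex function. The triangulation $\mathcal T$ is coherent: take $\sum_{i<j}\Phi(y_j-y_i)$, where $\Phi$ is the piecewise linear interpolation of $n\mapsto n^2$ at the integers.

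\subsection{Proof of Lemma~\ref{lem-res}}

Write $p_j=\sum_\beta a_{j,\beta}z^\beta$. For a simplex $\sigma$ with vertices in $\mathcal A$, let $[\sigma]=\det(a_{j,\beta})$, where $0\le j\le m$ and $\beta$ runs over the vertices of $\sigma$. We use the following theorem from \cite[Chapter~8, \S3]{GKZ}. {\em For every coherent triangulation with vertices in $\mathcal A$, the product $\pm\prod_\sigma[\sigma]^{\Vol\sigma}$ over its simplices is the initial form of $\Res$ for a suitable choice of weights of the variables.} Thus the Newton polytope of $\prod_{\sigma\in\mathcal T}[\sigma]$ is a face of the Newton polytope of $\Res$.

Order $\mathcal A$ so that $y_1+\dots+y_m$ is non-decreasing. Order the variables $a_{j,\beta}$ first by $j$ and then by $\beta$. The lexicographically leading term of $[\sigma]$ is $\pm\prod_ja_{j,y^j}$. The product of these terms over $\sigma\in\mathcal T$ is a vertex monomial of $\Res$ with coefficient $\pm1$. A simplex of $\mathcal T$ is determined by its $j$-th vertex and an ordering of the coordinate vectors. Hence all the exponents $e_{j,\beta}$ of this monomial are at most $m!$.

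Substitute $a_{j,\beta}=\sigma_{j,\beta}\zeta_{j,\beta}$. By Claim~\ref{cl-vertex},
\[
\Ex|\Res|^{-s}\le\prod_{j,\beta}\sigma_{j,\beta}^{-se_{j,\beta}}\,\Ex|\zeta_{j,\beta}|^{-se_{j,\beta}}.
\]
Since $se_{j,\beta}\le s\,m!<2$, the lemma follows. \hfill$\Box$

\subsection{Proof of Lemma~\ref{lem-prod}}

Poisson's formula \cite[Chapter~3, \S3]{CLO} states that
\[
\Res(P,p_0)=\pm\Res_\infty(P)^{N'}\prod_{x\in\cZ_P}p_0(x).
\]
Sombra's inequality \cite[Lemma~1.3]{So} states that
\[
|\Res(P,p_0)|\le\|p_0\|_1^{N^m}\prod_{j=1}^m\|p_j\|_1^{N'N^{m-1}}.
\]
First apply both with $\tau_0+\tau_1z_1+\dots+\tau_mz_m$ in place of $p_0$, where $|\tau_i|=1$, and average the logarithms over the torus. Put $\langle x\rangle=\max(1,|x_1|,\dots,|x_m|)$. By Jensen's formula, the average of $\log|\tau_0+\sum\tau_ix_i|$ is at least $\log\langle x\rangle$. Hence
\[
|\Res_\infty(P)|\prod_{x\in\cZ_P}\langle x\rangle\le(m+1)^{N^m}M^{mN^{m-1}}.
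\]
Now apply Poisson's formula to the given $p_0$, and use $|p_0(x)|\le M\langle x\rangle^{N'}$ for the zeroes outside $S$. \hfill$\Box$

\subsection{Proof of Lemma~\ref{lem-disc}}

Regard $J_P$ as an element of $\cP_{m(N-1)}$. Then
\[
\Res(P,J_P)=\pm\Res_\infty(P)\,\Disc(P).
\]
Here the discriminant $\Disc$ is a homogeneous polynomial with integer coefficients. It is irreducible over $\C$ and vanishes exactly on the systems with a singular zero in the projective space; see \cite[Section~3]{BJ}.

\begin{claim}\label{cl-disc}
The polynomial $\Disc$ has a vertex monomial whose exponents are all at most $C$.
\end{claim}

\begin{pf}
Let $\mathcal A'\subset\Z^{2m-1}$ be the set of exponents of the polynomial $p_1(z)+\sum_{j\ge2}\xi_jp_j(z)$ in the variables $(z,\xi)$. It is the product of $\mathcal A$ and the vertex set of a unit simplex $\Delta$ of dimension $m-1$. This polynomial has a critical zero $(z,\xi)$ exactly when $P(z)=0$ and $dp_1(z)+\sum\xi_jdp_j(z)=0$. The systems that have such a point with all coordinates non-zero are dense in the hypersurface $\{\Disc=0\}$. So, up to a constant factor, $\Disc$ is the $\mathcal A'$-discriminant of \cite{GKZ}. This is the Cayley trick.

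We use \cite[Chapter~10, Theorems~1.2 and~1.4]{GKZ}. {\em The $\mathcal A'$-discriminant divides the principal $\mathcal A'$-determinant. For every coherent triangulation with vertices in $\mathcal A'$, the latter polynomial has a vertex monomial in which the exponent of each variable is the total volume of the simplices that have the corresponding point as a vertex.}

The prisms $\sigma\times\Delta$, $\sigma\in\mathcal T$, form a coherent subdivision. A small generic perturbation of the heights refines it to a coherent triangulation. Each point of $\mathcal A'$ lies in at most $(m+1)!$ prisms, and their volume depends only on $m$. So the corresponding vertex monomial has bounded exponents. Finally, a vertex monomial of a product is a product of vertex monomials of the factors.
\end{pf}

The coefficient of the monomial in Claim~\ref{cl-disc} is a non-zero integer. So, for small $\kappa$, Claim~\ref{cl-vertex} gives $\Ex|\Disc(P)|^{-3\kappa}\le C^{N^m}$. Lemma~\ref{lem-res} in dimension $m-1$ gives the same bound for $\Res_\infty(P)$. For $m=1$, this bound is immediate, since $\Res_\infty(P)$ is the leading coefficient.

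Apply Lemma~\ref{lem-prod} with $p_0=J_P$, with $S$ the set of zeroes at which $|J_P|<1$, and with $M=m!\,N^m(1+\sum_j\|p_j\|_1)^m$. It gives
\[
\prod_{x\in\cZ_P}\max\big(1,|J_P(x)|^{-1}\big)\le\frac{(2^NM)^{CN^m}}{|\Res_\infty(P)|\,|\Disc(P)|}\,.
\]
The usual bounds for Gaussian moments give $\Ex M^{CN^m}\le e^{CN^m\log N}$. Raise the last display to the power $\kappa$ and apply H\"older's inequality to its three factors. This proves the lemma. \hfill$\Box$

\end{document}
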